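\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\VN}{\mathcal{N}}
\newcommand{\UO}{\mathcal{U}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Sg}{\mathfrak{S}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PU}{PU}
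\DeclareMathOperator{\PSL}{PSL}

\title{On the Galois Dependence of $L^2$-Betti Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a group and $K$ a number field. The independence conjecture of Jaikin-Zapirain predicts that the von Neumann rank of a matrix over $K[G]$ is the same for all embeddings of $K$ into $\C$. We disprove it, and we show that complex conjugation is the only non-trivial automorphism of $\Qb$ that preserves the rank over all torsion-free hyperbolic groups. Moreover, the set of embeddings at which a square matrix is $L^2$-invertible can be any set closed under complex conjugation. We also disprove the center conjecture: every real algebraic number lies in the $*$-regular closure of the rational group algebra of some torsion-free hyperbolic group. As an application, there is a self-adjoint matrix over an integral group ring for which $\sqrt2$ is an eigenvalue and $-\sqrt2$ is not.
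\end{abstract}

\maketitle

\section{Introduction}

Given a countable group $G$, the $L^2$-Betti numbers of a $\C[G]$-module $M$ are the dimensions of the modules $\Tor_k^{\C[G]}(\UO(G),M)$, where $\UO(G)$ is the ring of affiliated operators. They are governed by the von Neumann rank $\rk_G$ of matrices over $\C[G]$. Although the definition is analytic, these numbers often behave like algebraic invariants. For instance, P.~S\'anchez-Peralta \cite{SP} found an algebraic proof of the vanishing criterion of D.~Gaboriau \cite[Th\'eor\`eme 6.8]{Gab} and extended it to modules. The purpose of this article is to show that the vanishing of $L^2$-Betti numbers of modules is nevertheless not an algebraic property.

J.~Boschheidgen and A.~Jaikin-Zapirain suggest in \cite{BJ} that $\rk_G$ might admit a purely algebraic definition for every group. Such a definition would be insensitive to field automorphisms. This is the content of the \emph{independence conjecture} of Jaikin-Zapirain (see \cite{Jai} and \cite[Conjecture 1]{BJ}):

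\smallskip
\emph{If $\tau_1,\tau_2\colon K\to\C$ are embeddings of a field and $A$ is a matrix over $K[G]$, then $\rk_G(\tau_1(A))=\rk_G(\tau_2(A))$.}
\smallskip

For algebraic coefficients, positive results go back to J.~Dodziuk, P.~Linnell, V.~Mathai, T.~Schick and S.~Yates \cite{DLMSY} and to A.~Thom \cite{Thom}. The conjecture was proved for sofic groups in \cite{Jai}, and for locally indicable groups by Jaikin-Zapirain and D.~L\'opez-\'Alvarez \cite{JL}. Complex conjugation preserves the rank over every group. Our first result says that on the field $\Qb\subseteq\C$ of algebraic numbers there is no other symmetry.

\begin{thm}\label{thm:main}
Let $\sigma$ be an automorphism of $\Qb$ different from the identity and from complex conjugation. Then there are a torsion-free hyperbolic group $G$ and a matrix $A$ over $\Qb[G]$ such that
\[
\rk_G(\sigma(A))\neq\rk_G(A).
\]
\end{thm}

A companion problem concerns the $*$-regular closure $\RC_{K[G]}$ of $K[G]$ in $\UO(G)$, where $K\subseteq\C$ is closed under complex conjugation. The \emph{center conjecture}, also proved for sofic groups in \cite{Jai}, asserts that $\RC_{K[G]}\cap\C=K$. For $K=\Q$ this intersection is always contained in $\R$. Among algebraic numbers, this is the only restriction.

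\begin{thm}\label{thm:center}
For every real algebraic number $\lambda$ there is a torsion-free hyperbolic group $G$ such that $\lambda\in\RC_{\Q[G]}$.
\end{thm}

With Theorem~\ref{thm:center} at hand, we can prescribe the embeddings at which vanishing takes place.

\begin{thm}\label{thm:prescribed}
Let $K$ be a number field and $S$ a set of embeddings $K\to\C$ closed under complex conjugation. Then there are a torsion-free hyperbolic group $G$ and a square matrix $A$ over $K[G]$ such that $\tau(A)$ is invertible over $\UO(G)$ if and only if $\tau\notin S$.
\end{thm}

If $S$ is a proper subset, then $A$ defines a free resolution of length one of its cokernel $M$. All the $L^2$-Betti numbers of $\C\otimes_{K,\tau}M$ vanish for $\tau\notin S$, whereas those of degrees $0$ and $1$ are positive for $\tau\in S$.

The phenomenon is visible over the integers too. For a sofic group, the eigenvalues of a matrix over $\Z[G]$ acting on $\ell^2(G)^n$ come in complete Galois orbits \cite{Thom,Jai}. In general we have the following.

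\begin{cor}\label{cor:eigen}
Let $f\in\Z[x]$ be monic and irreducible, and let $S$ be a set of roots of $f$ closed under complex conjugation. Then there are a torsion-free hyperbolic group $G$ and a square matrix $B$ over $\Z[G]$ such that a root of $f$ is an eigenvalue of $B$ if and only if it lies in $S$. For $f=x^2-2$ and $S=\{\sqrt2\}$, the matrix $B$ can be taken self-adjoint.
\end{cor}

A counterexample to the independence conjecture cannot be sofic. Non-sofic hyperbolic groups were recently obtained by H.~Sandhu and Thom \cite{ST}, building on a construction of OpenAI \cite{OAIrf}, and by W.~Lee and A.~Miasnikov \cite{LM}. The determinant conjecture has been disproved as well \cite{OAIdet}. The hyperbolic examples just mentioned are detected by linear algebra in positive characteristic. Our argument takes place in characteristic zero and uses none of these results.

We start from an arrangement of totally geodesic curves on a compact quotient of the complex $2$-ball. Dehn filling provides an infinite covering in which every curve of the arrangement is compact. Families of holomorphic sections on these curves that agree at the crossings then form the kernel of a \emph{finite} matrix with algebraic coefficients. This kernel is large, because the curves lie on a surface carrying square integrable sections. A suitable Galois automorphism glues the same curves in a pattern where certain small quadrilaterals no longer close up, and this makes the kernel small.

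Several of these ideas have classical antecedents. The sensitivity of the fundamental group to Galois conjugation is due to J.-P.~Serre \cite{Serre}. Bergman kernels in towers of coverings were used by D.~Kazhdan \cite{Kaz} to study conjugates of arithmetic varieties. Infinite chains of compact curves appear in work around the Shafarevich conjecture \cite{Nori,BK}. Our proof is not effective, and it does not decide the algebraic eigenvalue conjecture or the L\"uck approximation conjecture for groups in characteristic zero.

\subsection*{Organization of the paper}

Section~\ref{sec:prelim} collects the results that we quote and introduces the surface. Section~\ref{sec:sections} contains the estimates on holomorphic sections. In Section~\ref{sec:profinite} we construct the groups and study cycles in the arrangement and the Galois action on paths. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and the remaining statements are deduced from it in Section~\ref{sec:prescribed}.

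\section{Preliminaries}\label{sec:prelim}

Modules are left modules, and matrices act on row vectors by right multiplication.

\subsection{Von Neumann dimension}

We refer to \cite{Luck} for the von Neumann algebra $\VN(G)$ of a countable group $G$, the $*$-regular ring $\UO(G)$ and the dimension $\dim_G$. For an $n\times m$ matrix $A$ over $\UO(G)$ we put
\[
\nul_G(A)=n-\rk_G(A)=\dim_G\{x\in\UO(G)^n: xA=0\}.
\]
If $A$ has entries in $\C[G]$, this is also the von Neumann dimension of the kernel of $A$ on $\ell^2(G)^n$. It does not change when $G$ is replaced by a larger group. A square matrix is invertible over $\UO(G)$ exactly when $\nul_G(A)=0$.

The next inequality is established in the proof of \cite[Theorem 5.1]{SP}.

\begin{lem}\label{lem:SP}
Let $N$ be a normal subgroup of $G$ and $T\subseteq G$ a finite set of representatives of distinct cosets of $N$. If $a_1,\dots,a_l\in\bigoplus_{t\in T}\UO(N)t$, then
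\[
\dim_N\Big(\sum_i\UO(N)a_i\Big)\leq|T|\,\dim_G\Big(\sum_i\UO(G)a_i\Big).
\]
\end{lem}

We also need that freely independent projections are in general position (see \cite[Example 3.6.7]{VDN}).

\begin{lem}\label{lem:freeproj}
Let $G=G_1*\dots*G_n$ and let $e_j\in\VN(G_j)$ be projections. Then $\rk_G(e_1\vee\dots\vee e_n)=\min\{1,\sum_j\rk_G(e_j)\}$.
\end{lem}

\subsection{The $*$-regular closure}

The ring $\RC_{\Q[G]}$ is the smallest $*$-regular subring of $\UO(G)$ containing $\Q[G]$. The inclusion $\Q[G]\to\RC_{\Q[G]}$ is an epimorphism of rings \cite[Proposition 6.1]{Jai}. Hence the zigzag description of epimorphisms \cite{Isb} gives the following.

\begin{lem}\label{lem:zigzag}
Every element of $\RC_{\Q[G]}$ can be written as $uPv$, where $u$ is a row and $v$ a column over $\RC_{\Q[G]}$, and the matrices $P$, $uP$ and $Pv$ have entries in $\Q[G]$.
\end{lem}

\subsection{Dehn fillings}

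Let $\Gamma$ be a finitely generated group, hyperbolic relative to proper finitely generated subgroups $H_1,\dots,H_r$. A \emph{filling} is the quotient of $\Gamma$ by the normal closure of subgroups $L_i\trianglelefteq H_i$. A statement holds for \emph{long} fillings if it holds whenever the $L_i$ avoid a certain finite subset of $\Gamma\setminus\{1\}$.

\begin{thm}\label{thm:filling}
With this notation, the following holds.
\begin{enumerate}[label=(\roman*)]
\item \textup{\cite[Theorem 1.1]{Osin}} Given a finite set $F\subseteq\Gamma$, long fillings are injective on $F$, contain the groups $H_i/L_i$ and are hyperbolic relative to them.
\item \textup{\cite[Section 4]{GM}} If $\Gamma$ is torsion-free, then every finite subgroup of a long filling is conjugate into some $H_i/L_i$.
\item \textup{\cite[Theorem 0.1(2)]{Dah}} If $P_i\geq H_i$ are finitely generated groups, then the group obtained by amalgamating each $P_i$ to $\Gamma$ along $H_i$ is hyperbolic relative to $P_1,\dots,P_r$.
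\end{enumerate}
\end{thm}

\subsection{The Galois action on paths}\label{subsec:paths}

Let $V$ be a smooth connected projective variety over $\Qb$ and $x,y\in V(\Qb)$. The profinite set of \'etale paths from $x$ to $y$ contains the countable set of \emph{topological} paths, namely those represented by a path in $V(\C)$. After descending $(V,x,y)$ to a number field $k$, the group $\Gal(\Qb/k)$ acts continuously on the \'etale paths. Two descents give the same action of an open subgroup.

A morphism of varieties over $\Qb$ induces a map on \'etale paths that is equivariant for an open subgroup. This map is injective if the morphism is finite \'etale. We use the following theorem of Y.~Hoshi and S.~Mochizuki, which extends results of Belyi and Matsumoto to projective curves.

\begin{thm}[{\cite[Theorem C]{HM}}]\label{thm:HM}
Let $\Sigma$ be a smooth projective geometrically connected curve of genus at least $2$ over a number field $k$. Then the outer action of $\Gal(\Qb/k)$ on the geometric \'etale fundamental group of $\Sigma$ is faithful.
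\end{thm}

\subsection{Hirzebruch's surface}\label{subsec:surface}

Consider the minimal resolution of the Kummer covering of exponent $5$ of the projective plane, branched along the six lines of the complete quadrilateral. It is a compact quotient of the complex hyperbolic plane $\B$ \cite{Hir}. Its fundamental group is commensurable with the projective unitary group over $\Z[\zeta_5]$ of a Hermitian form $h$ on $E^3$, where $E=\Q(\zeta_5)$; see \cite{YY}, or the weights $(2,2,2,2,2)/5$ in \cite{DM}. The linear relation between three concurrent lines of the quadrilateral gives a morphism from this surface onto the Fermat quintic curve.

We regard $\B$ as the set of $h$-negative lines in $\C^3$. Let $\Pi\leq\PU(2,1)$ be the image of the group of $E$-linear isometries of $h$. Passing to a finite covering if necessary, we fix for the rest of the paper:
\begin{itemize}
\item a torsion-free cocompact lattice $\Gamma\leq\Pi$, commensurated by $\Pi$;
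\item a model over $\Qb$ of $X=\Gamma\backslash\B$, and a surjective morphism $\varphi\colon X\to\Sigma$ over $\Qb$ onto a smooth projective curve of genus at least $2$.
\end{itemize}

A \emph{disc} is a complex geodesic, that is, the intersection of $\B$ with the projective line $v^\perp$ for a positive vector $v$. Two distinct discs have at most one common point. A disc is \emph{rational} if $v$ can be chosen in $E^3$, and a point of $\B$ is \emph{rational} if it is spanned by a vector of $E^3$. The crossing point of two rational discs is rational, and every rational point lies on infinitely many rational discs. We write $H_D$ for the stabilizer in $\Gamma$ of a disc $D$.

By the Cayley transform, unitary groups over $E$ are dense in the corresponding real unitary groups. Hence $\Pi$ is dense in $\PU(2,1)$, and the rational discs are dense among all discs. Likewise, the stabilizer $\Pi_D$ of a rational disc $D$ acts on $D$ through a dense subgroup of $\PSL_2(\R)$, and the stabilizer in $\Pi_D$ of a rational point of $D$ acts through a dense group of rotations.

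\begin{lem}\label{lem:algebraic}
The following holds.
\begin{enumerate}[label=(\roman*)]
\item For $g\in\Pi$, the surface $X_g=(\Gamma\cap g^{-1}\Gamma g)\backslash\B$ and the two finite \'etale maps $X_g\to X$ induced by $x\mapsto x$ and $x\mapsto gx$ are defined over $\Qb$.
\item If $D$ is a rational disc, then $H_D\backslash D$ is compact and its map to $X$ is defined over $\Qb$. Rational points of $\B$ project to $X(\Qb)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first map in (i) gives $X_g$ a model over $\Qb$. There are only finitely many surjective morphisms from a given projective variety onto a given variety of general type \cite{KO}. Hence the second map is defined over $\Qb$, and so is every automorphism of $X_g$.

A rational disc or point is the fixed set in $\B$ of the reflection $g\in\Pi$ in a vector of $E^3$. This involution induces an automorphism of $X_g$, and its fixed set in $\B$ covers a connected component of the fixed locus in $X_g$. That component is a smooth projective variety over $\Qb$. Finally, $H_D\backslash D$ is the normalization of the image of $D$ in $X$.
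\end{proof}

In particular, the $\Gamma$-orbit of a rational disc is locally finite in $\B$.

\section{Holomorphic sections along discs}\label{sec:sections}

Let $\LL$ be the square of the canonical bundle of $\B$, with its invariant Hermitian metric. We use the same symbol for its restrictions to discs and for the bundles induced on quotients. Let $B(x,r)$ denote a ball of radius $r$ inside a disc, and $a(r)$ its area. The norm $\|s\|$ is the $L^2$-norm with respect to area.

The group $\PU(2,1)$ is transitive on pointed discs. So, by the Cauchy estimates, there is a constant $\kappa$ such that every holomorphic section $s$ of $\LL$ on a disc satisfies
\begin{equation}\label{eq:cauchy}
|s(x)|^2\leq\kappa\int_{B(x,1)}|s|^2,\qquad
\big(|s(x)|-|s(y)|\big)^2\leq\kappa\,d(x,y)^2\int_{B(x,1)}|s|^2
\end{equation}
whenever $d(x,y)\leq1/2$. We fix $0<\varepsilon\leq1/2$ such that $4\kappa\varepsilon^2a(1)\leq1$ and $8\kappa a(\varepsilon)\leq1$.

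\begin{lem}\label{lem:sampling}
Let $D$ be a disc.
\begin{enumerate}[label=(\roman*)]
\item Let $C$ be the quotient of $D$ by a subgroup of $H_D$, with injectivity radius at least $1$. If $P\subseteq C$ is locally finite and $\varepsilon$-dense, then every square integrable holomorphic section $s$ of $\LL$ on $C$ satisfies
\[
2\kappa\|s\|^2\leq\sum_{q\in P}|s(q)|^2.
\]
\item Let $P\subseteq D$ be locally finite and $\varepsilon$-dense, let $p\in P$ and let $\eta>0$. For all sufficiently large $R$, every holomorphic section $s$ of $\LL$ on $D$ satisfies
\[
|s(p)|^2\leq\sum_{q\in P,\ 0<d(p,q)<R}|s(q)|^2+\eta\int_{B(p,R)}|s|^2.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $x\in C$ let $q(x)$ be a nearest point of $P$. By \eqref{eq:cauchy},
\[
|s(x)|^2\leq2|s(q(x))|^2+2\kappa\varepsilon^2\int_{B(x,1)}|s|^2.
\]
Integration over $C$ gives $\|s\|^2\leq2a(\varepsilon)\sum_q|s(q)|^2+\frac12\|s\|^2$, and (i) follows from the choice of $\varepsilon$.

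If (ii) fails, then there are radii $R_i\to\infty$ and sections $s_i$ with $|s_i(p)|=1$ for which the right hand side is less than $1$. By Montel's theorem, a subsequence converges locally uniformly to a holomorphic section $s$. It satisfies $|s(p)|=1$ and
\[
\sum_{q\neq p}|s(q)|^2+\eta\|s\|^2\leq1.
\]
Thus $s$ is square integrable and $\sum_{q\in P}|s(q)|^2<2$. On the other hand, $2\kappa\|s\|^2\geq2$ by \eqref{eq:cauchy}. This contradicts (i) for $C=D$.
\end{proof}

A single finite collection of curves on $X$ provides such a set $P$ on every disc.

\begin{lem}\label{lem:base}
There is a union $\DD_0$ of finitely many $\Gamma$-orbits of rational discs such that, for every disc $D'\notin\DD_0$, the points where $D'$ meets a member of $\DD_0$ are $\varepsilon$-dense in $D'$.
\end{lem}

\begin{proof}
The pointed discs $(D',x)$ form the projectivized tangent bundle of $\B$, on which $\Gamma$ acts cocompactly. For a rational disc $D$, let $U_D$ be the set of those $(D',x)$ for which $D'\neq D$ and $D'$ meets $D$ at distance less than $\varepsilon$ from $x$. These sets are open, and they cover the bundle because the rational discs are dense. Hence finitely many $\Gamma$-orbits of them suffice.
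\end{proof}

The last lemma of this section is the usual input for Poincar\'e series.

\begin{lem}\label{lem:peak}
There are constants $b,r_0>0$ with the following property. For every $x\in\B$ there is a holomorphic section $\psi_x$ of $\LL$ on $\B$ such that $|\psi_x(x)|=1$ and
\[
\sum_{\gamma\in\Gamma}|\psi_x(\gamma y)|\leq b\quad(y\in\B),\qquad
\sum_{\gamma\in\Gamma,\ d(x,\gamma x)\geq r_0}|\psi_x(\gamma x)|\leq\frac12.
\]
The first series converges locally uniformly in $y$.
\end{lem}

\begin{proof}
Identify $\B$ with the unit ball so that $x$ is the origin, and let $\psi_x$ be the multiple of $(dw_1\wedge dw_2)^2$ whose pointwise norm is $(1-|w|^2)^3$. The invariant volume is a multiple of $(1-|w|^2)^{-3}$ times the Lebesgue measure, so $|\psi_x|$ is integrable. Moreover, $\log|\psi_x|$ is Lipschitz for the hyperbolic metric, and the $\Gamma$-orbits are uniformly separated. Hence the sum of $|\psi_x(\gamma y)|$ over the points with $d(x,\gamma y)\geq r$ is at most a fixed multiple of the integral of $|\psi_x|$ over $\{z:d(x,z)\geq r-1\}$. This bound depends neither on $x$ nor on $y$, and it tends to $0$ as $r\to\infty$.
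\end{proof}

\section{Profinite features of the arrangement}\label{sec:profinite}

Let $\DD=\DD_0\sqcup\DD_1$, where $\DD_0$ is given by Lemma~\ref{lem:base} and $\DD_1$ is another finite union of $\Gamma$-orbits of rational discs, to be chosen in Section~\ref{sec:main}. Let $\Lambda$ be the bipartite graph with vertex set $\DD$ in which $D\in\DD_0$ and $D'\in\DD_1$ are joined by an edge when they meet. We call $D\cap D'$ the \emph{crossing point} of the edge. The graph $\Lambda$ has no multiple edges, and $\Gamma$ acts freely on its edges with finitely many orbits. Vertices of $\Lambda$ and of its quotients have \emph{type} $0$ or $1$ in the obvious sense.

Let $\Gamma_n$ be the intersection of all subgroups of index at most $n$ in $\Gamma$. Then $\bigcap_n\Gamma_n=1$, and $\widehat\Gamma=\varprojlim\Gamma/\Gamma_n$ is the profinite completion. We set
\[
N_n=\langle H_D\cap\Gamma_n: D\in\DD\rangle,\qquad Q_n=\Gamma/N_n,\qquad G_n=\Gamma_n/N_n.
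\]
The group $G_n$ acts freely on the vertices and edges of $\Lambda_n=N_n\backslash\Lambda$. Its quotient is the finite graph $\Theta_n=\Gamma_n\backslash\Lambda$, so we have a regular covering of graphs
\[
\pi\colon\Lambda_n\longrightarrow\Theta_n
\]
with group $G_n$. Choose representatives of the $\Gamma$-orbits in $\DD$, and let $H_1,\dots,H_r$ be their stabilizers.

\begin{lem}\label{lem:hyperbolic}
The group $\Gamma$ is hyperbolic relative to $H_1,\dots,H_r$, and $G_n$ is torsion-free and hyperbolic for all large $n$.
\end{lem}

\begin{proof}
Each $H_D$ acts cocompactly on the convex set $D$, so it is quasiconvex. If $D\neq D'$, then $H_D\cap H_{D'}=1$, since the axis of a non-trivial element would lie in $D\cap D'$. The first assertion now follows from \cite[Theorem 7.11]{Bow}.

The group $Q_n$ is the filling along the subgroups $H_i\cap\Gamma_n$. By Theorem~\ref{thm:filling}, for large $n$ it is hyperbolic relative to the finite groups $H_i/(H_i\cap\Gamma_n)$, and hence it is hyperbolic. Moreover, its finite subgroups are conjugate into these groups, so they inject into $\Gamma/\Gamma_n$. Thus the finite index subgroup $G_n$ is torsion-free.
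\end{proof}

We pass to the inverse limits $Q_\infty=\varprojlim Q_n$, $\Lambda_\infty=\varprojlim\Lambda_n$ and $\Theta_\infty=\varprojlim\Theta_n$. The group $Q_\infty$ acts on the graph $\Lambda_\infty$, and $\widehat\Gamma$ acts on $\Theta_\infty$. The limit map $\pi\colon\Lambda_\infty\to\Theta_\infty$ is bijective on the edges at each vertex. The next result says that $\Lambda_\infty$ has no new cycles.

\begin{prop}\label{prop:cycles}
Every embedded cycle of $\Lambda_\infty$ is a $Q_\infty$-translate of a cycle of $\Lambda$. In particular, $\Lambda_\infty$ has no multiple edges.
\end{prop}

\begin{proof}
The stabilizer of $D\in\DD$ in $Q_\infty$ is $\overline H_D=\varprojlim H_D/(H_D\cap\Gamma_n)$. Let $\Gamma^+$ be the abstract group obtained by amalgamating each $\overline H_i$ to $\Gamma$ along $H_i$.

We first show that the natural map $\Gamma^+\to Q_\infty$ is injective. A given element $g\neq1$ of $\Gamma^+$ lies in the amalgam of $\Gamma$ with some finitely generated groups $P_i$, where $H_i\leq P_i\leq\overline H_i$. This amalgam is hyperbolic relative to the $P_i$ by Theorem~\ref{thm:filling}(iii). The kernels of the surjections $P_i\to H_i/(H_i\cap\Gamma_n)$ decrease to the trivial group, and the filling along them is $Q_n$. So $g$ survives in $Q_n$ for large $n$ by Theorem~\ref{thm:filling}(i).

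The group $Q_\infty$ acts freely on the edges of $\Lambda_\infty$, and its orbits correspond to the $\Gamma$-orbits of edges of $\Lambda$. The edges of $\Lambda_\infty$ at $D\in\DD$ are the $\overline H_D$-translates of the edges of $\Lambda$ at $D$. Hence $\Gamma^+\Lambda$ is a union of connected components of $\Lambda_\infty$, and every cycle can be translated into it.

By the injectivity just proved, $\Lambda$ embeds in $\Lambda_\infty$, the vertex set of $\Gamma^+\Lambda$ is $\bigsqcup_i\Gamma^+/\overline H_i$, and each of its edges lies in $g\Lambda$ for exactly one coset $g\Gamma$. Joining each coset $g\Gamma$ to the vertices of $g\Lambda$ produces the Bass--Serre tree of $\Gamma^+$.

An embedded cycle therefore gives a closed walk in this tree that visits each vertex of the cycle exactly once. A closed walk in a tree must enter and leave such a vertex through the same neighbor. So consecutive edges of the cycle lie in the same translate $g\Lambda$, and hence all of them do.
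\end{proof}

We now turn to the Galois action. Let $\Sg$ be a closed subgroup of $\Gal(\Qb/\Q)$. Call a topological path between algebraic points of a variety \emph{$\Sg$-finite} if it is fixed, as an \'etale path, by an open subgroup of $\Sg$. By Section~\ref{subsec:paths}, this class of paths is closed under concatenation, inversion, images under morphisms over $\Qb$ and lifts to finite \'etale coverings.

For rational points $z,z'\in\B$, let $[z,z']$ be the projection to $X$ of a path from $z$ to $z'$. We write $z\approx z'$ if $[z,z']$ is $\Sg$-finite. This is an equivalence relation. It is invariant under $\Pi$ by Lemma~\ref{lem:algebraic}(i), because $[z,z']$ and $[gz,gz']$ are the two images of a single path in $X_g$.

\begin{prop}\label{prop:inequivalent}
Suppose that $\Sg$ is infinite, and let $D$ be a rational disc. Then every non-empty open subset of $D$ contains infinitely many pairwise inequivalent rational points.
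\end{prop}

\begin{proof}
Since $\Pi$ is dense in $\PU(2,1)$ and preserves $\approx$, we may assume that $\varphi$ is not constant on the image of $D$. Fix a rational point $z\in D$ and consider the subgroup
\[
\Delta=\{g\in\Pi_D: gz\approx z\}.
\]
It contains the stabilizer of $z$ in $\Pi_D$. The equivalence classes in the dense orbit $\Pi_Dz$ are the sets $g\Delta z$, and they correspond bijectively to the cosets $g\Delta$.

Suppose that $\Delta$ has finite index in $\Pi_D$. Then $H=\Delta\cap H_D$ has finite index in $H_D$ and consists of $\Sg$-finite loops. The holomorphic map $H\backslash D\to\Sigma$ is not constant, so the image of $H$ has finite index in $\pi_1(\Sigma)$. In the corresponding finite \'etale covering $\Sigma'$ of $\Sigma$, all topological loops at the base point are $\Sg$-finite. As $\pi_1(\Sigma')$ is finitely generated, an open subgroup of $\Sg$ acts trivially on its profinite completion. That subgroup is trivial by Theorem~\ref{thm:HM}, which is impossible because $\Sg$ is infinite.

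Hence $\Pi_Dz$ splits into infinitely many classes. If $\Delta$ fixes $z$, the classes are single points and we are done. Otherwise, the closure of the image of $\Delta$ in $\PSL_2(\R)$ properly contains the group of rotations about $z$, which is a maximal subgroup. In that case every class is dense in $D$, and the result follows again.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\Sg$ be the set of all $\sigma\in\Gal(\Qb/\Q)$ such that $\rk_G(\sigma(A))=\rk_G(A)$ for every torsion-free hyperbolic group $G$ and every matrix $A$ over $\Qb[G]$. This is a subgroup containing complex conjugation. It is closed, since $\sigma(A)$ is a locally constant function of $\sigma$. By the Artin--Schreier theorem, finite subgroups of $\Gal(\Qb/\Q)$ have order at most $2$. So it is enough to prove that $\Sg$ is finite. We assume that it is infinite, and we find an element of $\Sg$ that changes the rank of a matrix.

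\subsection{The arrangement}

Let $\alpha$ be the sum of the areas of the curves $H_D\backslash D$, where $D$ runs over representatives of the $\Gamma$-orbits in $\DD_0$. Fix an integer $m\geq2$ such that
\begin{equation}\label{eq:m}
\frac{6\kappa}{m}<\frac1{4b^2\alpha}.
\end{equation}
For each representative $D$, choose finitely many open balls of radius $1/(2m)$ whose $H_D$-translates cover $D$. In each ball choose $m$ pairwise inequivalent rational points $p_1,\dots,p_m$, as Proposition~\ref{prop:inequivalent} allows. Through each $p_j$ choose a rational disc $D_j\notin\DD_0$. Let $\DD_1$ consist of the $\Gamma$-translates of all the discs so chosen. We use the notation of Section~\ref{sec:profinite} for the resulting arrangement.

Let $e_j$ be the edge of $\Lambda$ joining $D$ to $D_j$. A \emph{cluster} is a $\Gamma$-translate of one of the finitely many tuples $(e_1,\dots,e_m)$. Every point of a disc $D\in\DD_0$ is within distance $1/m$ of all the crossing points of some cluster at $D$.

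Let $\nu\geq1$ bound the number of edges at a disc of $\DD_0$ whose crossing points lie in a ball of radius $1$. Put $\eta=\kappa/(m\nu)$. By Lemma~\ref{lem:base}, the set $P_j$ of crossing points on $D_j$ is $\varepsilon$-dense. We fix $R\geq1$ such that Lemma~\ref{lem:sampling}(ii) holds with this $\eta$ for the finitely many triples $(D_j,P_j,p_j)$, and hence for their $\Gamma$-translates.

\subsection{The automorphism}

By Lemma~\ref{lem:algebraic}, there is a number field $k$ over which $X$, the curves $H_D\backslash D\to X$ for $D\in\DD$, all the crossing points on these curves and a base point of $X$ are defined. The closure of $\Gamma_n$ is characteristic in $\widehat\Gamma$, so the tower of pointed coverings $X_n=\Gamma_n\backslash\B$ descends to $k$. Thus $\Gal(\Qb/k)$ acts compatibly on the sets $X_n(\Qb)$ and normalizes the deck groups.

An \'etale path in $X$ is the same as a $\widehat\Gamma$-orbit of pairs of points of $\varprojlim X_n(\Qb)$, and this identification respects the Galois action. The path $[z,z']$ corresponds to the orbit of $(z,z')$.

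Let $p_j$ and $p_l$ be distinct crossing points of a cluster. Since $p_j\not\approx p_l$, the stabilizer of $[p_j,p_l]$ in the compact group $\Sg\cap\Gal(\Qb/k)$ is closed and has empty interior. The elements whose inverse carries $[p_j,p_l]$ to a topological path form a countable union of cosets of this stabilizer. By Baire's theorem, we can fix $\sigma\in\Sg\cap\Gal(\Qb/k)$ such that
\begin{equation}\label{eq:sigma}
\sigma^{-1}[p_j,p_l]\text{ is not topological, for every cluster and all }j\neq l.
\end{equation}

The vertex $c$ of $\Theta_n$ represented by a disc $D$ corresponds to the compact curve $C_c=(H_D\cap\Gamma_n)\backslash D$, which is a component of the pullback of $H_D\backslash D$ to $X_n$. An edge of $\Theta_n$ corresponds to an edge of $\Gamma\backslash\Lambda$ together with a point of $X_n$ above its crossing point. It marks a point on the curve of each of its two ends. Consequently $\sigma$ acts on the graphs $\Theta_n$, compatibly with $n$, and it acts trivially on $\Gamma\backslash\Lambda$. We obtain a second regular covering with group $G_n$,
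\[
\sigma\pi\colon\Lambda_n\longrightarrow\Theta_n.
\]

A \emph{test path} of a cluster $(e_1,\dots,e_m)$ at $D$ is a path $(e_j,e)$ of length two in $\Lambda$, starting at $D$, such that the crossing point $q$ of $e$ satisfies $0<d(p_j,q)<R$. Each cluster has finitely many test paths.

\begin{claim}\label{claim:distinct}
The following holds for all large $n$. Take a cluster at $D$ and a vertex $v$ of $\Lambda_n$ such that $\sigma\pi(v)$ is the image of $D$. Project the test paths of the cluster to $\Theta_n$ and lift them through $\sigma\pi$, starting at $v$. Then distinct test paths give distinct endpoints.
\end{claim}

\begin{proof}
The map $\sigma\pi$ is equivariant for the surjection $Q_n\to\Gamma/\Gamma_n$ obtained by composing the natural one with conjugation by $\sigma$. The kernel $G_n$ is transitive on the fibers. So, for a given $n$, the assertion depends only on the $\Gamma$-orbit of the cluster, and it suffices to treat one orbit.

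Regard $e_1$ as an edge of $\Lambda_\infty$. Since $\sigma$ acts trivially on $\Gamma\backslash\Lambda$, we have $\sigma\pi(e_1)=ge_1$ in $\Theta_\infty$ for some $g\in\widehat\Gamma$. Lift the $g$-translates of the test paths through $\sigma\pi\colon\Lambda_\infty\to\Theta_\infty$, starting at $D$. On each $\Theta_n$ the element $g$ acts as an element of $\Gamma$. So it is enough to show that these finitely many lifts have distinct endpoints in $\Lambda_\infty$.

The edges of $\Lambda$ inject into those of $\Theta_\infty$, so the lifts are distinct and do not backtrack. Suppose that two of them have the same endpoint. As $\Lambda_\infty$ has no multiple edges, they form an embedded cycle of length four, and their first edges lie above $ge_j$ and $ge_l$ with $j\neq l$. By Proposition~\ref{prop:cycles}, this pair of first edges is a $Q_\infty$-translate of a pair $(e,e')$ of edges of $\Lambda$. Hence, in $\Theta_\infty$,
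\[
\sigma^{-1}(ge_j,ge_l)\in\widehat\Gamma\cdot(e,e').
\]
Passing to crossing points, we find that $\sigma^{-1}[p_j,p_l]$ is topological. This contradicts \eqref{eq:sigma}.
\end{proof}

\subsection{The matrix}

Fix $n$ so large that Claim~\ref{claim:distinct} holds, the group $G=G_n$ is torsion-free and hyperbolic, and the injectivity radius of $X_n$ exceeds $R$ and $r_0$. For $\tau\in\{1,\sigma\}$ consider the $G$-equivariant operator between Hilbert direct sums
\[
\bigoplus_{v\in V(\Lambda_n)}H^0(C_{\tau\pi(v)},\LL)\longrightarrow\bigoplus_{e\in E(\Lambda_n)}\LL_{\tau\pi(e)}.
\]
Here $\LL_{\tau\pi(e)}$ is the fiber at the point of $X_n$ attached to $\tau\pi(e)$. If $e$ joins $v$ of type $0$ to $w$ of type $1$, then the $e$-coordinate of the image of a family $s$ is the difference of the values of $s_v$ and $s_w$ at the marked points. Let $\KK^\tau$ be the kernel.

There are finitely many $G$-orbits of summands, and each summand is finite-dimensional and defined over $\Qb$. Choose orbit representatives in $\Lambda_n$ and bases over $\Qb$. Then the operator for $\tau=1$ is given by a matrix $A$ over $\Qb[G]$. Since $\LL$ is defined over $k$, the automorphism $\sigma$ induces semilinear isomorphisms between the $\Qb$-forms,
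\[
H^0(C_c,\LL)\to H^0(C_{\sigma c},\LL),\qquad \LL_e\to\LL_{\sigma e},
\]
and they commute with evaluation. In the transported bases, the operator for $\tau=\sigma$ is given by $\sigma(A)$. Thus
\[
\nul_G(A)=\dim_G\KK^1,\qquad\nul_G(\sigma(A))=\dim_G\KK^\sigma.
\]

Put $\|s\|_0^2=\sum_v\|s_v\|^2$, the sum being over the vertices of type $0$. Let $s$ be any family whose members agree along the edges, and write $s(e)$ for the common value at $e$. Lemma~\ref{lem:sampling}(i), the inequality \eqref{eq:cauchy} and the definition of $\nu$ give
\begin{equation}\label{eq:type1}
\sum_{w\text{ of type }1}\|s_w\|^2\leq\frac1{2\kappa}\sum_e|s(e)|^2\leq\nu\|s\|_0^2.
\end{equation}
So restriction to the vertices of type $0$ maps $\KK^\tau$ isomorphically onto a closed invariant subspace. For $v$ of type $0$ and $x\in C_{\tau\pi(v)}$ set
\[
\rho^\tau_v(x)=\sup\{|s_v(x)|^2: s\in\KK^\tau,\ \|s\|_0\leq1\}.
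\]
This equals $\sum_i|s^i_v(x)|^2$ for any basis $(s^i)$ of $\KK^\tau$ that is orthonormal for $\|\cdot\|_0$. By the definition of the von Neumann dimension,
\begin{equation}\label{eq:dim}
\dim_G\KK^\tau=\sum_v\int_{C_{\tau\pi(v)}}\rho_v^\tau,
\end{equation}
where $v$ runs over representatives of the $G$-orbits of vertices of type $0$. For both values of $\tau$, the total area of the domain of integration is $[\Gamma:\Gamma_n]\alpha$.

\begin{claim}\label{claim:lower}
We have $\rho^1_v(x)\geq1/(4b^2\alpha)$ for all $v$ and $x$.
\end{claim}

\begin{proof}
Lift $x$ to a point, still denoted by $x$, of a disc representing $v$. The Poincar\'e series $s=\sum_{\gamma\in N_n}\gamma^*\psi_x$ is an $N_n$-invariant holomorphic section on $\B$. By Lemma~\ref{lem:peak} and the choice of $n$, it satisfies $|s|\leq b$ and $|s(x)|\geq1/2$.

Since $N_n$ contains every $H_D\cap\Gamma_n$, the restrictions of $s$ to the discs of $\DD$ define a family of sections $s_u\in H^0(C_{\pi(u)},\LL)$ that agree along the edges. Unfolding the series gives
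\[
\|s\|_0^2\leq b\sum_{u\text{ of type }0}\int_{C_{\pi(u)}}|s_u|\leq b\sum_{D\in\DD_0}\int_D|\psi_x|\leq b^2\alpha.
\]
By \eqref{eq:type1} this family belongs to $\KK^1$, and the claim follows.
\end{proof}

\begin{claim}\label{claim:upper}
We have $\rho^\sigma_v(x)\leq6\kappa/m$ for all $v$ and $x$.
\end{claim}

\begin{proof}
Let $s\in\KK^\sigma$ with $\|s\|_0\leq1$. Lift $x$ to a disc $D$ representing $\sigma\pi(v)$, and choose a cluster $(e_1,\dots,e_m)$ at $D$ whose crossing points $p_j$ are within distance $1/m$ of the lift. Let $w_j$ be the endpoint of the lift of $e_j$ through $\sigma\pi$ that starts at $v$. We pull $s_v$ back to $D$ and $s_{w_j}$ back to $D_j$.

Each point $q\in P_j$ with $0<d(p_j,q)<R$ comes from at least one test path. Choose one, and let $u(j,q)$ be the endpoint of its lift. This vertex has type $0$. The sections $s_{w_j}$ and $s_{u(j,q)}$ agree at $q$, so $|s_{w_j}(q)|^2\leq\kappa\|s_{u(j,q)}\|^2$ by \eqref{eq:cauchy}. The ball $B(p_j,R)\subseteq D_j$ embeds in the curve of $w_j$. Hence Lemma~\ref{lem:sampling}(ii) and \eqref{eq:type1} give
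\[
|s_v(p_j)|^2=|s_{w_j}(p_j)|^2\leq\kappa\sum_q\|s_{u(j,q)}\|^2+\eta\nu.
\]
By Claim~\ref{claim:distinct}, the vertices $u(j,q)$ are pairwise distinct as both $j$ and $q$ vary. Therefore
\[
\sum_{j=1}^m|s_v(p_j)|^2\leq\kappa+m\eta\nu=2\kappa,
\]
and $|s_v(p_j)|^2\leq2\kappa/m$ for some $j$. A final application of \eqref{eq:cauchy} yields
\[
|s_v(x)|^2\leq2|s_v(p_j)|^2+\frac{2\kappa}{m^2}\leq\frac{6\kappa}m.\qedhere
\]
\end{proof}

Claims~\ref{claim:lower} and~\ref{claim:upper}, together with \eqref{eq:m} and \eqref{eq:dim}, show that $\nul_G(\sigma(A))<\nul_G(A)$. This contradicts $\sigma\in\Sg$. Hence $\Sg$ is finite, and Theorem~\ref{thm:main} is proved.\qed

\section{Prescribed vanishing}\label{sec:prescribed}

The class of torsion-free hyperbolic groups is closed under finite free products. We first use free factors to turn a difference of ranks into a difference between vanishing and non-vanishing.

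\begin{lem}\label{lem:column}
Let $G'=G*\langle t\rangle$ with $t$ of infinite order, and let $u$ be the column with entries $t,t^2,\dots,t^n$. Let $M$ be a finitely generated submodule of $\UO(G)^n$ and put $M'=\UO(G')M$. Then
\[
\dim_{G'}\{x\in M':xu=0\}=\max\{0,\dim_GM-1\}.
\]
\end{lem}

\begin{proof}
Put $\delta=\min\{1,\dim_GM\}$. We must show that the left ideal $J=M'u$ has dimension $\delta$, and the upper bound is clear.

The $j$th coordinates of those $x\in M$ with $x_1=\dots=x_{j-1}=0$ form a finitely generated left ideal of $\UO(G)$. It is generated by a projection $e_j$, and $\sum_j\rk_G(e_j)=\dim_GM$. Let $N$ be the normal closure of $G$ in $G'$, which is the free product of the groups $t^{-j}Gt^j$. Choose such an $x$ with $x_j=e_j$. Then $t^{-j}xu\in J$ is a polynomial in $t$ over $\UO(N)$, of degree less than $n$, with constant term $t^{-j}e_jt^j$.

It follows that $J$ contains a polynomial $y$ of degree less than $n$ whose constant term is the join of the projections $t^{-j}e_jt^j$. This join has rank $\delta$ by Lemma~\ref{lem:freeproj}. Filtering by lowest degree, we see that $y,ty,\dots,t^{l-1}y$ span a $\UO(N)$-module of dimension at least $l\delta$. It is supported on at most $l+n$ cosets of $N$. By Lemma~\ref{lem:SP}, $\dim_{G'}J\geq l\delta/(l+n)$ for every $l$.
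\end{proof}

\begin{cor}\label{cor:subtract}
Let $K$ be a field, $A$ a matrix over $K[G]$ and $r\geq0$ an integer. There are a finitely generated free group $F$ and a square matrix $A'$ over $K[G*F]$ such that, for every embedding $\tau\colon K\to\C$,
\[
\nul_{G*F}(\tau(A'))=\max\{0,\nul_G(\tau(A))-r\}.
\]
\end{cor}

\begin{proof}
Append to $A$ a total of $r$ columns as in Lemma~\ref{lem:column}, each with its own free generator. The resulting matrix $A_1$, of size $n\times l$ say, has the required nullities. For each $\tau$, the row space of $\tau(A_1)$ has dimension at most $n$. So $n$ further columns of the same kind form an $l\times n$ matrix $U$ that is injective on this row space. We take $A'=A_1U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
Let $\mathcal G$ be the free product of countably many copies of each torsion-free hyperbolic group. It is a countable group whose non-trivial conjugacy classes are infinite, so $\VN(\mathcal G)$ is a factor. The ring $\RC=\RC_{\Q[\mathcal G]}$ is the directed union of the rings $\RC_{\Q[G]}$, where $G$ runs over the finite subproducts. As $\RC$ is regular, $\Omega'=\RC\cap\C$ is a field. We must prove that $\Omega=\Omega'\cap\Qb$ contains all real algebraic numbers.

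\begin{claim}\label{claim:disjoint}
The multiplication map $\RC\otimes_\Omega\Qb\to\UO(\mathcal G)$ is injective.
\end{claim}

\begin{proof}
Otherwise, take a shortest relation $\sum_i\theta_ir_i=0$ in which the $\theta_i\in\Qb$ are linearly independent over $\Omega$ and the $r_i\in\RC$ are non-zero. Multiplying on both sides by elements of $\RC$, we may assume that $r_1=e$ is a non-zero projection and that $r_i\in e\RC e$ for all $i$.

The commutator of the relation with $ege$, for $g\in\mathcal G$, is a shorter relation. Hence each $r_i$ commutes with $e\,\C[\mathcal G]\,e$. This set is dense in $e\,\VN(\mathcal G)\,e$ for the measure topology, and the latter algebra is a factor. Therefore $r_i=\lambda_ie$ with $\lambda_i\in\C$.

Choose a finite subproduct $G$ with $e\in\VN(G)$, and a further infinite cyclic free factor $\langle t\rangle$. If $n\rk_G(e)\geq1$, then $x=\sum_{j=1}^nt^{-j}et^j$ is invertible in $\UO(\mathcal G)$ by Lemma~\ref{lem:freeproj}, and hence in $\RC$. Since $\lambda_ix=\sum_jt^{-j}r_it^j\in\RC$, we get $\lambda_i\in\Omega'$.

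Now $\Omega$ is algebraically closed in $\Omega'$ and the characteristic is zero, so $\Omega'$ and $\Qb$ are linearly disjoint over $\Omega$. This contradicts the equalities $\sum_i\theta_i\lambda_i=0$ and $\lambda_1=1$.
\end{proof}

Let $L$ be a finite extension of $\Omega$ and $A$ a matrix over $L[\mathcal G]$ with $n$ rows. If $A$ annihilates a non-zero vector of $(\RC\otimes_\Omega L)^n$, then Claim~\ref{claim:disjoint} shows that $\tau(A)$ has non-zero kernel for every $\Omega$-embedding $\tau\colon L\to\C$. Otherwise, since every module over the regular ring $\RC$ is flat, $A$ is injective on
\[
(\UO(\mathcal G)\otimes_\Omega L)^n=\bigoplus_\tau\UO(\mathcal G)^n,
\]
and every $\tau(A)$ has zero kernel. Thus, for $\sigma\in\Gal(\Qb/\Omega)$, the nullity of a matrix $A$ over $\Qb[\mathcal G]$ vanishes if and only if that of $\sigma(A)$ does.

Suppose that such a $\sigma$ is neither the identity nor complex conjugation. By Theorem~\ref{thm:main}, there is a matrix $A$ over a finite subproduct for which $A$ and $\sigma(A)$ have different nullities. Taking a block sum of copies of $A$, we may assume that they differ by at least $1$. Apply Corollary~\ref{cor:subtract} with $r$ the ceiling of the smaller one. Exactly one of $A'$ and $\sigma(A')$ then has nullity zero, a contradiction. Hence $\Gal(\Qb/\Omega)$ fixes $\Qb\cap\R$, and so $\Qb\cap\R\subseteq\Omega$.
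\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prescribed}]
Write $K=\Q(\theta)$ and
\[
q(x)=\prod_{\tau\in S}(x-\tau(\theta))=\sum_i\lambda_ix^i.
\]
The $\lambda_i$ are real algebraic numbers. By Theorem~\ref{thm:center}, after taking a free product, they all lie in $\RC_{\Q[G]}$ for one torsion-free hyperbolic group $G$. Write $\lambda_i=u_iP_iv_i$ as in Lemma~\ref{lem:zigzag}. Let $P$ be the block sum of the $P_i$, let $y$ be the row with blocks $\theta^iu_iP_i$, and let $z$ be the column with blocks $P_iv_i$. Then
\[
A_0=\begin{pmatrix}P&z\\ y&0\end{pmatrix}
\]
has entries in $K[G]$. For every embedding $\tau$, elementary row and column operations over $\UO(G)$ transform $\tau(A_0)$ into the block sum of $P$ and the scalar $-q(\tau(\theta))$. So the nullity of $\tau(A_0)$ is $\nul_G(P)+1$ if $\tau\in S$, and $\nul_G(P)$ otherwise. The theorem follows from Corollary~\ref{cor:subtract} with $r=\lceil\nul_G(P)\rceil$.
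\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eigen}]
Let $K=\Q(\theta)$ with $f(\theta)=0$, and identify the embeddings of $K$ with the roots of $f$. Take $G$ and $A$ from Theorem~\ref{thm:prescribed}, and clear denominators so that $A$ has entries in $\Z[\theta][G]$. Over the group $G*\langle t\rangle$, form the matrix $\theta I+tA$. Replacing $\theta$ by the companion matrix of $f$ gives an integral matrix $B$. Over $\C$, it is conjugate to the block sum of the matrices $\tau(\theta)I+t\,\tau(A)$.

For $|\zeta|=1$, the substitution $t\mapsto\zeta t$ induces a trace-preserving automorphism of $\VN(G*\langle t\rangle)$. So if $t\,\tau(A)$ had a non-zero eigenvalue, it would have a whole circle of eigenvalues of the same positive multiplicity. This is impossible, because eigenspaces are independent and their dimensions have bounded sum. Moreover, zero is an eigenvalue of $t\,\tau(A)$ exactly when $\tau\in S$. Hence the eigenvalues of $B$ are exactly the elements of $S$.

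For the last assertion, take $A$ over $\Z[\sqrt2][G]$ such that $A$ has non-zero kernel and its Galois conjugate $\widetilde A$ has zero kernel. In $\sqrt2\,I+AA^*$, replace $\sqrt2$ by the symmetric matrix $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. The result is a self-adjoint matrix over $\Z[G]$, unitarily equivalent to the block sum of
\[
\sqrt2\,I+AA^*\qquad\text{and}\qquad-\sqrt2\,I+\widetilde A\widetilde A^*.
\]
The first block has the eigenvalue $\sqrt2$ and is bounded below by $\sqrt2$. The second does not have the eigenvalue $-\sqrt2$.
\end{proof}

\end{document}
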